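\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\L{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\pl}{+_{\L}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\hgt}{\operatorname{ht}}

\title[Schubert classes in complex cobordism]{Schubert classes in the complex cobordism of flag varieties and of loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

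\begin{abstract}
We construct Schubert classes in the complex bordism, and hence in every complex oriented (co)homology theory, of Kac--Moody flag varieties. These include the based loop spaces of simply connected compact Lie groups. The class of a Schubert variety is characterized by a condition at the fixed points of the principal circle action. It is defined over the Lazard ring, it depends on no reduced word or resolution, and it is computed by a recursion of Kazhdan--Lusztig type. We prove that it restricts to the fundamental class on the smooth locus, that it is compatible with pull-backs and products, and that it satisfies an inversion formula. We also construct torus equivariant classes in finite and affine types. A variant lifts the Kazhdan--Lusztig Schubert classes of Lenart--Zainoulline from the hyperbolic formal group law to the universal one.
\end{abstract}

\maketitle
\tableofcontents

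\section{Introduction}

Let $G$ be a complex semisimple group, or more generally a Kac--Moody group, and let $X=G/P$ be one of its flag varieties. Among these spaces are the affine Grassmannians, which have the homotopy types of the based loop spaces $\Omega K$ of simply connected compact Lie groups (Garland--Raghunathan \cite{GarRag}). The Schubert varieties $X_w$ give a basis $[X_w]$ of the ordinary homology of $X$ and a basis $[\mathcal O_{X_w}]$ of its $K$-homology.

For an arbitrary complex oriented theory $E$, the module $E_*(X)$ is still free, with one generator for each $w$. However, a singular variety has no evident fundamental class in such a theory. Bressler--Evens \cite{BE1}, \cite{BE2} therefore used Bott--Samelson resolutions. They found that the relevant braid relations hold only for the formal group laws $u+v-\beta uv$, so that in general the resulting classes depend on a reduced word for $w$. Much of the later theory is written in terms of these classes (see e.g.\ Calm\`es--Zainoulline--Zhong \cite{CZZ}, Hudson--Matsumura--Perrin \cite{HMP}).

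Nakagawa--Naruse \cite{NN} realized the $E$-(co)homology of the loop spaces of the infinite classical groups by symmetric functions, and introduced the universal factorial Schur $P$- and $Q$-functions. They constructed these functions algebraically because, as they explain in \cite[\S 1]{NN}, no geometric definition or characterization of Schubert classes was available in generalized (co)homology, either for $G/P$ or for affine Grassmannians. The purpose of this paper is to give one.

Let us recall what is known about this problem. Ganter--Ram \cite{GanRam} asked for classes which are the fundamental classes for smooth $X_w$ and are compatible with pull-backs, and they treated rank two. For the {\it hyperbolic} formal group law, Lenart--Zainoulline \cite{LZ} defined classes by means of the Kazhdan--Lusztig basis (see \cite{LZZ} for $G/P$). Their conjecture that these are the fundamental classes for smooth $X_w$ was proved by Lenart--Su--Zainoulline--Zhong \cite{LSZZ}. This is the work closest to ours. It rests on an action of the Hecke algebra which is special to that formal group law. The elliptic classes of Rim\'anyi--Weber \cite{RW} are also independent of reduced words, but they are meromorphic in additional dynamical parameters. Finally, one can push forward the class of a functorial resolution of $X_w$. Such a class depends on the resolution algorithm, and we know of no formula for it in terms of the root system.

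Our approach is through the bordism of circle actions. The {\it principal circle}, on which every simple root has weight one, acts on $X$ with one fixed point in each Schubert cell $C_v$. We orient it so that the weights of the cells are negative. Call an $S^1$-vector bundle over a closed manifold with trivial action {\it reduced} if it is nonzero, its weights are positive, and its summand of largest weight is a trivial bundle. Our first main result (Theorem \ref{thm:main}) is the following characterization.

\begin{quote}\it
For each $w$ there is a closed stably complex $S^1$-manifold $M$ with an equivariant map to $X_w$ such that, up to bordism, the neighbourhood of the fixed set over $w$ is $C_w$, and the neighbourhood of the fixed set over each $v<w$ is the product of $C_v$ with a disjoint union of reduced bundles. All such $M$ define the same class $S_w\in MU_{2\ell(w)}(X)$, and these classes form a basis over the Lazard ring.
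\end{quote}

\noindent
We call $S_w$ the {\it universal Schubert class}. We shall establish
\begin{itemize}
\item the {\it smoothness property}: on the smooth locus of $X_w$, the class $S_w$ is the fundamental class (Theorem \ref{thm:smooth});
\item the {\it pull-back}, {\it factorization} and {\it stability properties} (Theorem \ref{thm:funct});
\item a {\it recursion formula}, which uses only the root system and the formal group law (Theorem \ref{thm:rec});
\item the {\it duality theorem}, which provides the cohomology Schubert classes and an analogue of the Kazhdan--Lusztig inversion formula (Theorem \ref{thm:dual});
\item the {\it specialization property}: $S_w$ becomes $[X_w]$ in homology and $[\mathcal O_{X_w}]$ in $K$-homology (Theorem \ref{thm:spec}).
\end{itemize}

Our second main result (Theorems \ref{thm:KL} and \ref{thm:T}) compares this construction with the hyperbolic one. A variant $S'_w$ has the same properties, and its local invariants are lifts of the Kazhdan--Lusztig polynomials to complex bordism. In finite and affine types both constructions can be carried out equivariantly for the maximal torus, after the choice of a generic circle. The classes of \cite{LZ} and the smoothness theorem of \cite{LSZZ} are then obtained by specialization.

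Everything rests on a decomposition $\cF=\cU\oplus\cN$ of the ring of fixed point data (Theorem \ref{thm:dec}). Here $\cU$ consists of the data of closed manifolds and $\cN$ is spanned by the reduced bundles. We prove it with the classical filtration by isotropy groups (Conner--Floyd \cite{CF}, Hamrick--Ossa \cite{HO}), for which additive splittings are known (Hattori--Taniguchi \cite{HT}; see also Sinha \cite{Sin}). The point of our complement is that it is closed under products and contains all representations with positive weights. The passage from such a decomposition to a basis is a Birkhoff factorization in the sense of Atkinson \cite{Atk} and Connes--Kreimer \cite{CK}, and it is modelled on Kazhdan--Lusztig \cite{KL}. Circle actions were used to normalize bases of $K$-theory and cohomology by Guillemin--Kogan \cite{GK} and McDuff--Tolman \cite{MT}.

In Section \ref{sec:circle} we prove the decomposition and show how to compute it. In Section \ref{sec:def} we define the Schubert classes, and in Section \ref{sec:prop} we establish their properties and apply them to loop spaces. Section \ref{sec:KL} treats the specializations. Section \ref{sec:T} treats the torus equivariant theory and ends with remarks on the limits of the construction.

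\section{Bordism of circle actions}\label{sec:circle}

\subsection{Notation}
Let $\L=MU_*$ be the Lazard ring. We write $u\pl v$ for the universal formal group law and $[n](t)$ for its $n$-series. Degrees of bordism classes are half of real dimensions. For a compact torus $K$ we put $MU_K^*(Y)=MU^*(EK\times_KY)$. A {\it $K$-manifold} is a smooth manifold $M$ with a smooth action and an invariant complex structure on $TM\oplus\mathbb R^k$, where $K$ acts trivially on $\mathbb R^k$. For closed $M$ we denote the push-forward to a point by $\int_M$.

Let $\C_n$ be the representation of $S^1$ of weight $n$, so that $MU^*_{S^1}(\mathrm{pt})=\L[[t]]$ with $t=c_1(\C_1)$. The fixed components $F$ of a closed $S^1$-manifold $M$ are stably complex, and their normal bundles $N_F$ are complex. The {\it localization formula} (tom Dieck \cite{tD}, Quillen \cite{Qui}) states that
\[
\int_M\eta=\sum_F\int_F\frac{\eta|_F}{e(N_F)}\quad\text{in }(\L\otimes\Q)((t))
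\]
for $\eta\in MU^*_{S^1}(M)$, where $e$ denotes the equivariant Euler class.

\subsection{Fixed point data}
Let $\cU$ be the bordism ring of closed $S^1$-manifolds. It contains $\L$ as the subring of trivial actions. Let $\cF$ be the bordism ring of pairs $(F,N)$, where $F$ is a closed stably complex manifold and $N=\bigoplus_{n\ne0}N_n\otimes\C_n$ is a complex $S^1$-vector bundle over it. We grade $\cF$ by the total spaces of the bundles. The standard computation of $MU_*(BU(r))$ (Adams \cite[Part II]{Ada}) gives
\[
\cF=\L[\,y_{n,k}\mid n\ne0,\ k\ge0\,],\qquad \deg y_{n,k}=k+1 .
\]
The generators are chosen so that, with $y_n(u)=\sum_k y_{n,k}u^k$, we have
\begin{equation}\label{eq:data}
[F,N]=\int_F\prod_{n}\prod_i y_n(u_{n,i}),
\end{equation}
where the $u_{n,i}$ are the Chern roots of $N_n$. We put $z_n=y_{n,0}=[\mathrm{pt},\C_n]$. An isolated fixed point with weights $n_1,\dots,n_d$ thus has the class $z_{n_1}\cdots z_{n_d}$.

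There is a ring homomorphism $\cU\to\cF$ given by $[M]\mapsto\sum_F[F,N_F]$. More generally, let $M\to Y$ be an equivariant map to a space with isolated fixed points. For a fixed point $v\in Y$, we write $[M]_v\in\cF$ for the sum over the components $F$ which are mapped to $v$.

\subsection{Decomposition Theorem}

\begin{defn}[Reduced bundles]
A pair $(F,N)$ is {\it reduced} if $N\neq0$, all weights of $N$ are positive, and $N_m$ is a trivial bundle for the largest weight $m$. Let $\cN\subset\cF$ be the subgroup generated by the reduced pairs.
\end{defn}

Put $\cF_{<m}=\L[\,y_{n,k}\mid 0<n<m,\ k\geq 0\,]$. Then
\[
\cN=\bigoplus_{m\ge1}\cN_m,\qquad \cN_m=\bigoplus_{j\ge1}z_m^j\,\cF_{<m}.
\]

\begin{theorem}[Decomposition Theorem]\label{thm:dec}
The homomorphism $\cU\to\cF$ is injective, and
\[
\cF=\cU\oplus\cN,\qquad \cN\cdot\cN\subset\cN .
\]
\end{theorem}

\begin{proof}
The last assertion holds because $\cN_{m'}\cN_m\subset\cN_m$ for $m'\le m$.

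Let $B(m)$ be the bordism group of closed $S^1$-manifolds whose isotropy groups have order at most $m$. Put $B(0)=0$ and $B(\infty)=\varinjlim B(m)$. We use the long exact sequences of Conner--Floyd for families of subgroups (\cite{CF}; see \cite{HO}, \cite{HT} for unitary circle actions):
\begin{gather}
\cdots\to B(\infty)\to\cU\to\cF\xrightarrow{\ \partial\ }B(\infty)\to\cdots,\label{eq:CF1}\\
\cdots\to B(m-1)\to B(m)\xrightarrow{\ \psi_m\ }R(m)\to B(m-1)\to\cdots.\label{eq:CF2}
\end{gather}
Here $\partial[F,N]$ is the class of the sphere bundle $S(N)$. The group $R(m)$ is the bordism group of pairs $(Y,\nu)$, where $Y$ is a closed manifold with a free action of $S^1/\Z_m$, and $\nu$ is a complex $S^1$-bundle over $Y$ with no nonzero vector fixed by $\Z_m$. The map $\psi_m$ takes a manifold to its $\Z_m$-fixed set together with the normal bundle.

Let $\pi:Y\to Y/S^1$ be the quotient map. The bundle $\nu$ can be written uniquely as $\bigoplus_{0<n<m}\pi^*\nu_n\otimes\C_n$. Hence $(Y,\nu)$ amounts to the stably complex manifold $Y/S^1$, equipped with the circle bundle $\pi$ and the vector bundles $\nu_n$. Up to a shift of degree, this gives
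\[
R(m)\cong MU_*(\C P^\infty)\otimes_\L\cF_{<m}.
\]

Consider a reduced pair $(F,N'\oplus\C_m^j)$, where $j\ge1$ and the weights of $N'$ lie between $1$ and $m-1$. The isotropy groups of its sphere bundle have order at most $m$. The $\Z_m$-fixed set is $F\times S(\C_m^j)$, with normal bundle $N'$. Its class in $R(m)$ is therefore $\pm[\C P^{j-1}]\otimes[F,N']$. The classes $[\C P^{j-1}]$, $j\geq1$, form an $\L$-basis of $MU_*(\C P^\infty)$. Thus the composite $\cN_m\to B(m)\to R(m)$ is an isomorphism.

In particular $\psi_m$ is onto, so \eqref{eq:CF2} breaks into short exact sequences. By induction, $\cN_1\oplus\dots\oplus\cN_m\to B(m)$ is an isomorphism for every $m$. Hence $\partial$ maps $\cN$ isomorphically onto $B(\infty)$, and the theorem follows from \eqref{eq:CF1}.
\end{proof}

\subsection{Computation of the decomposition}
For $m\ge1$ we define a homomorphism of $\L$-algebras $\rho_m:\cF\to(\cF_{<m}\otimes\Q)((t))$ by comparing coefficients of powers of $u$ in
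\[
\rho_m\bigl(y_{n+jm}(u)\bigr)=
\begin{cases}
y_n\bigl([j](t)\pl u\bigr)&(0<n<m,\ j\in\Z),\\[2pt]
\bigl([j](t)\pl u\bigr)^{-1}&(n=0,\ j\ne0).
\end{cases}
\]
It is the identity on $\cF_{<m}$ and it sends $z_m$ to $t^{-1}$. We regard $t$ as the first Chern class of the representation $\C_m$ of $S^1/\Z_m$.

\begin{lem}\label{lem:loc}
Let $f:M\to Y$ be an equivariant map from a closed $S^1$-manifold to a finite $S^1$-complex with isolated fixed points. Let $\xi\in MU^*_{S^1/\Z_m}(Y^{\Z_m})$. Then the sum
\[
\sum_{v\in Y^{S^1}}\xi|_v\cdot\rho_m([M]_v)
\]
has no pole at $t=0$.
\end{lem}

\begin{proof}
The set $M^{\Z_m}$ is a closed $S^1/\Z_m$-manifold. Its normal bundle has the form $\bigoplus_{0<n<m}\nu_n\otimes\C_n$, where the $\nu_n$ are $S^1/\Z_m$-bundles. Let $\eta$ be the product of the series $y_n(u)$, taken over all $n$ and all equivariant Chern roots $u$ of $\nu_n$. This is a characteristic class with coefficients in $\cF_{<m}$, so the integral of $f^*\xi\cdot\eta$ over $M^{\Z_m}$ lies in $\cF_{<m}[[t]]$.

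On a fixed component $(F,N)$ we have $\nu_n=\bigoplus_jN_{n+jm}\otimes\C_{jm}$. The normal bundle of $F$ in $M^{\Z_m}$ is $\bigoplus_{j\neq0}N_{jm}\otimes\C_{jm}$. By \eqref{eq:data}, the contribution of $F$ to the localization formula is $\xi|_{f(F)}\cdot\rho_m([F,N])$. Hence the integral equals the sum in the statement.
\end{proof}

\begin{prop}\label{prop:alg}
An element $f\in\cF$ lies in $\cU$ if and only if no $\rho_m(f)$ has a pole. Otherwise, let $m$ be the largest integer for which $\rho_m(f)$ has a pole. Then the component of $f$ in $\cN_m$ is the polar part of $\rho_m(f)$, with $t^{-1}$ replaced by $z_m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:loc} with $Y$ a point, the elements of $\rho_m(\cU)$ have no poles. If $f\notin\cU$, write $f=c+f_1+\dots+f_m$ with $c\in\cU$, $f_i\in\cN_i$ and $f_m\ne0$. For $i<k$ the series $\rho_k(f_i)=f_i$ is constant in $t$. Hence $\rho_k(f)$ has no pole for $k>m$, and the polar part of $\rho_m(f)$ is $\rho_m(f_m)\neq0$.
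\end{proof}

Thus the decomposition of $f$ is found by subtracting polar parts in decreasing order of $m$. One starts from the largest absolute value of a weight occurring in $f$.

\section{Universal Schubert classes}\label{sec:def}

\subsection{Flag varieties and the principal circle}
For the facts on Kac--Moody groups used here, see Kumar \cite{Kum}. Let $B\subset P\subset G$ be the standard Borel subgroup and a parabolic subgroup whose Weyl group $W_P$ is finite. We identify $W/W_P$ with the set $W^P$ of minimal representatives, with its length function $\ell$ and Bruhat order. The flag variety $X=G/P$ is the union of the cells $C_v=BvP/P$. The Schubert variety $X_w=\bigsqcup_{v\le w}C_v$ is projective of dimension $\ell(w)$.

Let $T$ be the compact torus whose character group is the root lattice. We let each element of $T$ act on $X$ through its inverse. Then $C_v$ is a representation with the weights $-\beta$, where $\beta$ runs over
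\[
\Inv(v)=\{\beta>0\mid v^{-1}\beta<0\}.
\]
The {\it principal circle} $S^1\subset T$ is the one on which each simple root has weight $1$. A root $\beta$ has weight $\hgt\beta$ on it, and its fixed points in $X$ are the points $v\in W^P$. We put
\[
z_\beta=z_{\hgt\beta},\qquad d_v=[\mathrm{pt},C_v]=\prod_{\beta\in\Inv(v)}z_{-\beta}.
\]

For a finite union $Y$ of Schubert varieties, the cell decomposition shows that $MU^*_{S^1}(Y)$ is free over $\L[[t]]$ and reduces to $MU^*(Y)$ at $t=0$. We denote its dual module by $MU_*^{S^1}(Y)$, and the union of these duals by $MU_*^{S^1}(X)$. Setting $t=0$ gives $MU_*(X)$.

\subsection{The module of fixed point data}

\begin{defn}
Let $\cS$ be the set of vectors $g=(g_v)_{v\in W^P}$ with entries in $\cF$ for which there is an equivariant map $M\to X$ from a closed $S^1$-manifold such that $[M]_v=d_vg_v$ for all $v$.
\end{defn}

This is a $\cU$-module, and its elements have finite support. By the localization formula, the class of $M$ in $MU_*^{S^1}(X)$ is the functional
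\begin{equation}\label{eq:class}
\xi\longmapsto\sum_v\xi|_v\cdot\rho_1(d_vg_v).
\end{equation}
It depends only on $g$, and we call it the {\it class of $g$}.

\begin{lem}\label{lem:Bvar}
A $B$-equivariant morphism $M\to X$ from a smooth projective variety defines an element of $\cS$.
\end{lem}

\begin{proof}
Let $U_v\subset B$ be the unipotent subgroup with roots $\Inv(v)$. It acts simply transitively on $C_v$. Hence, along a fixed component $F$ over $v$, its infinitesimal action embeds the trivial bundle with fibre $\operatorname{Lie}U_v\cong C_v$ equivariantly into $N_F$. Taking an invariant complement, we see that $d_v$ divides $[F,N_F]$.
\end{proof}

For each $w$ choose a Bott--Samelson resolution $Z_w\to X_w$. It has isolated fixed points and is an isomorphism over $C_w$. Its vector $r_w=(r_{v,w})_v\in\cS$ therefore satisfies $r_{w,w}=1$, and $r_{v,w}=0$ unless $v\le w$. The entry $r_{v,w}$ is homogeneous of degree $\ell(w)-\ell(v)$.

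\begin{lem}\label{lem:key}
Let $g\in\cS$ and $v\in W^P$. If $g_u=0$ for all $u>v$, then $g_v\in\cU$. Consequently the vectors $r_w$ form a basis of $\cS$ over $\cU$.
\end{lem}

\begin{proof}
Represent $g$ by a map to a finite union $Y\supset X_v$ of Schubert varieties, and fix $m\ge1$. The space $Y^{\Z_m}$ is the union of the complex representations $C_u^{\Z_m}$. Let $Y'$ be the union of those with $u\not\ge v$, and put $Y''=Y'\cup C_v^{\Z_m}$. Both sets are closed.

The Thom class of $C_v^{\Z_m}$ is an element of $MU^*_{S^1/\Z_m}(Y'',Y')$. It extends to the pair $(Y^{\Z_m},Y')$, because each remaining cell contributes only in even degrees. We obtain a class $\xi$ such that $\xi|_u=0$ for $u\not\ge v$, and $\xi|_v$ is the Euler class of $C_v^{\Z_m}$.

In the sum of Lemma \ref{lem:loc} only the term for $v$ survives. Hence $\xi|_v\,\rho_m(d_v)\,\rho_m(g_v)$ has no pole. The Euler class $\xi|_v$ cancels the factors $\rho_m(z_{-\beta})$ with $m\mid\hgt\beta$. Each other factor of $\rho_m(d_v)$ is a power series whose constant term is some $z_n$, so it is invertible as a power series over the fraction field of $\cF_{<m}$. Therefore $\rho_m(g_v)$ has no pole. As $m$ was arbitrary, Proposition \ref{prop:alg} gives $g_v\in\cU$.

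For the last assertion, take $v$ maximal in the support of $g$, replace $g$ by $g-g_vr_v$, and repeat. This shows that the $r_w$ span $\cS$. They are independent by triangularity.
\end{proof}

\subsection{Definition of $S_w$ and Basis Theorem}
We shall apply the construction to $\cN$ and to two groups derived from it, so we make the following definition.

\begin{defn}
A {\it normalization} is a graded subgroup $\cP\subset\cF$ such that $\cF=\cU\oplus\cP$ and $\cP\cdot\cP\subset\cP$. It is {\it positive} if $z_n\in\cP$ for all $n>0$.
\end{defn}

By Theorem \ref{thm:dec}, $\cN$ is a positive normalization.

\begin{theorem}[Basis Theorem]\label{thm:main}
Let $\cP$ be a normalization.
\begin{enumerate}
\item For each $w\in W^P$ there is a unique vector $e_w=(e_{v,w})_v\in\cS$ such that
\[
e_{w,w}=1,\qquad e_{v,w}\in\cP\quad(v\ne w).
\]
\item We have $e_w=r_w+\sum_{u<w}c_{u,w}r_u$, where $c_{u,w}\in\cU$ has degree $\ell(w)-\ell(u)$. In particular, $e_{v,w}$ has degree $\ell(w)-\ell(v)$ and vanishes unless $v\le w$, and $e_w$ is represented by a map to $X_w$.
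\item The classes $S_w$ of the vectors $e_w$ form a basis of $MU_*^{S^1}(X)$ over $\L[[t]]$. Their images form a basis of $E_*(X)$ over $E_*$ for every complex oriented theory $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with $g=r_w$, and go through the elements $v<w$ in order of decreasing length. At $v$, write $g_v=c+p$ with $c\in\cU$ and $p\in\cP$, and replace $g$ by $g-c\,r_v$. This puts the entry at $v$ into $\cP$, and otherwise changes only entries below $v$. At the end we have a vector satisfying (1) and (2). It is represented by $Z_w\sqcup\bigsqcup_u c_{u,w}\times Z_u$.

The difference of two vectors as in (1) has all its entries in $\cP$. By Lemma \ref{lem:key}, the entry at a maximal element of its support would lie in $\cU\cap\cP=0$. This proves uniqueness.

Since $Z_w\to X_w$ is an isomorphism over the open cell, the classes $[Z_w]$ form bases of the modules in (3). By (2), the $S_w$ are obtained from them by a unitriangular change.
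\end{proof}

\begin{defn}[Universal Schubert classes]
For $\cP=\cN$, we call $S_w$ the {\it universal Schubert class} of $X_w$. We use the same name for its image in $MU_*(X)$.
\end{defn}

\subsection{Examples}\label{subsec:ex}
For $m\geq1$ put
\[
\omega_m=z_1z_m+z_{-1}z_{m+1}-z_mz_{m+1}.
\]
This is the change in fixed point data caused by blowing up a point with weights $m$ and $m+1$. Hence $\omega_m\in\cU$, and its underlying bordism class is $\delta=[\C P^1]^2-[\C P^2]$. In both examples below, the only singular point of $X_w$ is the point $v=1$, so only one entry has to be corrected.

\begin{ex}
The Schubert divisor $X_w$ in the Lagrangian Grassmannian $LG(2)$ has the singularity $x_1x_3=x_2^2$, where the subscripts indicate weights. Its minimal resolution $M$ has the data
\[
z_1^2+z_{-1}z_3=\omega_2+(z_2z_3-z_1z_2+z_1^2)
\]
over the singular point. Therefore
\[
e_{1,w}=z_2z_3-z_1z_2+z_1^2,\qquad S_w=[M]-\delta\,[\mathrm{pt}]\ \text{ in }MU_4(X).
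\]
\end{ex}

\begin{ex}\label{ex:node}
The Schubert divisor in $Gr(2,4)$ has the singularity $x_1x_3=x_2x_2'$. A small resolution has the data $z_2(z_1^2+z_{-1}z_3)$ over it, so it remains to decompose $z_2\omega_2$. We find
\begin{align*}
\rho_2(z_2\omega_2)&=(z_1^2-y_{1,1})\,t^{-1}+O(1),\\
\rho_1\bigl(z_2(\omega_2-z_1^2+y_{1,1})\bigr)&=-t^{-3}+\delta\,t^{-1}+O(1).
\end{align*}
By Proposition \ref{prop:alg},
\[
e_{1,w}=z_2^2z_3-z_1z_2^2+(2z_1^2-y_{1,1})z_2-z_1^3+\delta z_1 .
\]
\end{ex}

\section{Properties of the Schubert classes}\label{sec:prop}

In this section $\cP$ is any positive normalization.

\subsection{Smoothness Property}

\begin{theorem}[Smoothness Property]\label{thm:smooth}
If $X_w$ is smooth at $v$, then
\[
e_{v,w}=\prod_\beta z_\beta,
\]
where $\beta$ runs over the positive real roots with $v<s_\beta v\le w$ in $W/W_P$. The image of $S_w$ in $MU_*(X_w,\operatorname{Sing}X_w)$ is the fundamental class of the smooth locus. In particular, if $X_w$ is smooth, then $S_w=[X_w\hookrightarrow X]$.
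\end{theorem}

\begin{proof}
Let $M\to X_w$ be a projective $B$-equivariant resolution which is an isomorphism over the smooth locus (Koll\'ar \cite[Chapter 3]{Kol}). By Lemma \ref{lem:Bvar} it defines a vector $g\in\cS$. At a smooth point $u$, the tangent space of $X_w$ is the direct sum of the tangent lines of the $T$-stable curves through $u$ (\cite[Chapter XII]{Kum}). Hence $g_u$ is the product in the statement, formed for $u$. So $g_w=1$, and $g_u\in\cP$ at the other smooth points.

Put $h=g-e_w$. Its entries at smooth points lie in $\cP$. The singular locus is closed and $B$-stable, so if $u$ is smooth and $u<u'\le w$, then $u'$ is smooth. If $u$ were maximal among the smooth points with $h_u\ne0$, Lemma \ref{lem:key} would give $h_u\in\cU\cap\cP=0$. Hence $h$ vanishes at all smooth points. It is therefore a $\cU$-linear combination of vectors $r_u$ with $X_u\subset\operatorname{Sing}X_w$. All the assertions follow.
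\end{proof}

\subsection{Pull-back, Factorization and Stability Properties}

\begin{theorem}\label{thm:funct}
\quad
\begin{enumerate}
\item Let $B\subset Q\subset P$, and suppose that $G/Q\to G/P$ restricts to a smooth surjection $p:X_{w'}\to X_w$. Then $S_{w'}=p^*S_w$. This applies in particular to the full preimage of any $X_w$.
\item For $X=X_1\times X_2$ we have $S_{(w_1,w_2)}=S_{w_1}\times S_{w_2}$.
\item The inclusion of the flag variety of a standard Levi subgroup takes $S_w$ to $S_w$. The automorphisms of the Dynkin diagram which preserve $P$ permute the classes $S_w$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Represent $e_w$ as in the proof of Theorem \ref{thm:main}, and form the fibre product with $X_{w'}$. Let $u\le w'$ and $v=p(u)$. The resulting data over $u$ are $d_ve_{v,w}$ times the class of the tangent space at $u$ of the fibre of $p$. The negative weights of this tangent space are those of the kernel of $T_uC_u\to T_vC_v$. So the data equal $d_u\,e_{v,w}\,m_u$, where $m_u$ is a monomial in the $z_\beta$ with $\beta>0$.

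For $u=w'$ we have $e_{v,w}m_u=1$. For $u<w'$ the product $e_{v,w}m_u$ has positive degree, so either $v\ne w$ or $m_u\ne1$. It then lies in $\cP$, because $\cP$ is positive and closed under products. By uniqueness,
\begin{equation}\label{eq:pull}
e_{u,w'}=e_{v,w}\,m_u .
\end{equation}

(2) The principal circle of $G_1\times G_2$ is the diagonal one. The vector with entries $e_{v_1,w_1}e_{v_2,w_2}$ belongs to $\cS$ and satisfies the conditions of Theorem \ref{thm:main} (1).

(3) These maps preserve the cells and the heights of roots, so they preserve the conditions of Theorem \ref{thm:main} (1).
\end{proof}

\subsection{Recursion Formula}
By \eqref{eq:pull} it is enough to compute the $e_{v,w}$ for $P=B$, which we assume in this subsection. Let $s$ be a simple reflection, with simple root $\alpha$ and minimal parabolic subgroup $P_s$. Replacing $M\to G/B$ by $M\times_{G/P_s}G/B$ defines a $\cU$-linear operator $A_s$ on $\cS$. For $v<vs$ and $\beta=v\alpha$ we have $d_{vs}=d_vz_{-\beta}$, and the fibre of $G/B\to G/P_s$ has the weights $\beta$ and $-\beta$ at $v$ and $vs$. Therefore
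\begin{equation}\label{eq:As}
(A_sg)_{vs}=g_v+z_{-\beta}\,g_{vs},\qquad (A_sg)_v=z_\beta\,(A_sg)_{vs}.
\end{equation}
If $Z_w$ is defined by the reduced word $s_1\cdots s_l$, then $r_w=A_{s_l}\cdots A_{s_1}r_1$, where $r_1$ is the vector of the base point.

\begin{theorem}[Recursion Formula]\label{thm:rec}
Let $w<ws$. There are elements $\mu_u\in\cU$ such that
\[
A_se_w=e_{ws}+\sum_{u<ws,\ us<u}\mu_ue_u .
\]
Thus, for $vs<v<ws$, the elements $\mu_v\in\cU$ and $e_{v,ws}\in\cP$ are the two components of
\[
\mu_v+e_{v,ws}=e_{vs,w}+z_{v\alpha}\,e_{v,w}-\sum_{v<u<ws,\ us<u}\mu_u\,e_{v,u}.
\]
For $v<vs$ we have $e_{v,ws}=z_{v\alpha}\,e_{vs,ws}$.
\end{theorem}

\begin{proof}
Consider the submodule of all $g\in\cS$ with $g_v=z_{v\alpha}g_{vs}$ whenever $v<vs$. It contains $A_se_w$ by \eqref{eq:As}, and it contains every $e_u$ with $us<u$ by \eqref{eq:pull}. If $g$ belongs to it, then any maximal element $u$ of the support of $g$ satisfies $us<u$. By Lemma \ref{lem:key} and descending induction, the submodule is spanned by these $e_u$. The vector $A_se_w$ is supported on $\{v\le ws\}$ and has the entry $1$ at $ws$. This gives the first formula, and the others are its entries.
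\end{proof}

This is the recursion for the Kazhdan--Lusztig polynomials, with $z_{v\alpha}$ in the place of $q$. For $\cP=\cN$, the components are found by Proposition \ref{prop:alg}.

\subsection{Duality}
Inversion on $S^1$ defines an involution $\sigma$ of $\cF$ which exchanges $y_{n,k}$ and $y_{-n,k}$ and preserves $\cU$. Hence $\overline\cP=\sigma(\cP)$ is a normalization. Let $\overline e_w$ and $\overline S_w$ be the corresponding vectors and classes.

\begin{defn}[Cohomology Schubert classes]
Let $\{S^w\}$ be the formal basis of $MU^*_{S^1}(X)$ which is dual to $\{\overline S_w\}$.
\end{defn}

If $W$ is finite, let $w_0$ be its longest element, and let $u^\vee\in W^P$ represent $w_0u$. The opposite Schubert variety is $X^w=w_0X_{w^\vee}$. Conjugation by $w_0$ inverts the principal circle. So the translate $w_0S_{w^\vee}$ is an $S^1$-equivariant class on $X^w$, and its fixed point data are obtained by applying $\sigma$.

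\begin{theorem}[Duality]\label{thm:dual}
\quad
\begin{enumerate}
\item We have $S^w|_v=0$ unless $w\le v$, and $S^w|_w$ is the Euler class of $C_w$. On the flag variety of a standard Levi subgroup, $S^w$ restricts to $S^w$ if this variety contains $w$, and to $0$ otherwise.
\item If $W$ is finite, then $S^w$ is the Poincar\'e dual of $w_0S_{w^\vee}$.
\item If $P=B$, then $\overline e_{v,w}=(-1)^{\ell(w)-\ell(v)}\sigma(e_{v,w})$. If moreover $W$ is finite, then
\[
\sum_u(-1)^{\ell(w)-\ell(u)}\,e_{w_0u,\,w_0v}\;e_{u,w}=\delta_{v,w}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The first assertion follows from \eqref{eq:class} and the triangularity of the matrix $(\overline e_{v,w})$. The second is dual to the stability of the classes $\overline S_w$, which holds by the proof of Theorem \ref{thm:funct} (3).

(2) For $g,h\in\cS$ put $\langle h,g\rangle=\sum_u\sigma(h_{u^\vee})g_u$. We claim that this lies in $\cU$. By Lemma \ref{lem:key} we may take $g$ and $h$ to be the vectors of Bott--Samelson varieties $Z$ and $Z'$. The map $Z\to X$ and the translate of $Z'\to X$ by $w_0$ are equivariant for opposite Borel subgroups, so they are transverse. The tangent space $T_uX$ has the class $d_u\sigma(d_{u^\vee})$. Hence the fibre product is a closed $S^1$-manifold with the fixed point data
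\[
\sum_u\frac{\sigma(d_{u^\vee}h_{u^\vee})\cdot d_ug_u}{d_u\,\sigma(d_{u^\vee})}=\langle h,g\rangle .
\]
This proves the claim. It also shows that $\rho_1\langle h,g\rangle$ is the intersection pairing of the class of $g$ with the translate of the class of $h$.

Now consider $\langle e_{v^\vee},\overline e_w\rangle$. It equals $1$ for $v=w$. For $v\ne w$ every term lies in $\overline\cP$, so the sum lies in $\cU\cap\overline\cP=0$. Thus
\begin{equation}\label{eq:dual}
\sum_u\sigma(e_{u^\vee,v^\vee})\,\overline e_{u,w}=\delta_{v,w},
\end{equation}
and (2) follows.

(3) Put $j(f)=(-1)^{\deg f}\sigma(f)$. This is a ring involution of $\cF$ which preserves $\cU$ and carries $\cP$ onto $\overline\cP$. We let it act on vectors entrywise.

For a simple reflection $s$ with root $\alpha$, put $(K_sg)_v=(z_{v\alpha}+z_{-v\alpha})g_v$. Let $L$ be the line bundle on $G/B$ with weight $v\alpha$ at $v$. The operator $K_s$ corresponds to replacing $f:M\to G/B$ by $\mathbb P(f^*L\oplus\C)$, so it preserves $\cS$. Since $j(z_\beta)=-z_{-\beta}$, formula \eqref{eq:As} gives
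\[
jA_sj=A_s-K_s .
\]
As $j(r_1)=r_1$, we get $j(r_w)\in\cS$ for all $w$, and hence $j(\cS)\subset\cS$. By uniqueness, $j(e_w)=\overline e_w$. Substituting this in \eqref{eq:dual} and applying $\sigma$ gives the inversion formula.
\end{proof}

\subsection{Loop spaces}\label{subsec:loop}

\begin{cor}
Let $K$ be a simply connected compact simple Lie group, and let $E$ be a complex oriented theory. The classes $S_w$ and $\overline S_w$ form two bases of $E_*(\Omega K)$, and the classes $S^w$ form a formal basis of $E^*(\Omega K)$. The same holds for $\Omega SU$, $\Omega Sp$ and $\Omega_0SO$, with partitions as indices in the first case and strict partitions in the other two.
\end{cor}

\begin{proof}
The first assertion is the case of the affine Grassmannian. By Bott periodicity, the last three spaces are $BU$, $Sp/U$ and $SO/U$. These are the unions of the Grassmannians, the Lagrangian Grassmannians and the maximal orthogonal Grassmannians along inclusions of Levi type. Theorems \ref{thm:funct} (3) and \ref{thm:dual} (1) allow us to pass to the limit.
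\end{proof}

Through the isomorphisms of \cite[\S 5]{NN}, we obtain Schubert bases of the rings of universal Schur $P$- and $Q$-functions and of their duals. On each finite Grassmannian, $S^\lambda$ is the class of an opposite Schubert variety by Theorem \ref{thm:dual} (2). By Theorem \ref{thm:spec} below, it therefore specializes to the classes represented by $P_\lambda$, $Q_\lambda$ (Pragacz \cite{Pra}) and by $GP_\lambda$, $GQ_\lambda$ (Ikeda--Naruse \cite{IN}).

\section{Specializations}\label{sec:KL}

\subsection{The two-parameter Todd genus}
Let $H=\Z[a+b,ab]\subset\Z[a,b]$, and let $\varphi:\L\to H$ classify the hyperbolic formal group law
\[
\frac{u+v-(a+b)uv}{1-ab\,uv}.
\]
Then $\varphi[\C P^n]=\sum_{i=0}^na^ib^{n-i}$. Hence $\varphi$ maps the subring $\L_0=\Z[[\C P^1],[\C P^2]]$, generated by $[\C P^1]$ and $[\C P^2]$, isomorphically onto $H$.

Extend $\varphi$ to a ring homomorphism $\chi:\cF\to\Z[a,b]$ by sending the series $y_n(u)$ to the constant $b$ for $n>0$, and to the constant $a$ for $n<0$. We use the rigidity theorem of Atiyah--Hirzebruch, in the form given by Krichever \cite{Kri}. It states that the equivariant genus of a closed $S^1$-manifold is independent of $t$, and that
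\begin{equation}\label{eq:rigid}
\varphi(\rho_1(c))=\chi(c)\in H\qquad(c\in\cU).
\end{equation}
Consequently, in the theory $MU^{S^1}_*(X)\otimes_\L H$ (completed in $t$), the class of a vector $\sum c_ur_u$ is $\sum\chi(c_u)[Z_u]$.

Call a polynomial in $a,b$ {\it small} if it involves only monomials $a^ib^j$ with $i<j$. Every polynomial is uniquely the sum of a symmetric one and a small one, and products of small polynomials are small.

\begin{lem}
The group
\[
\cN'=\{f\in\L_0\oplus\cN\mid\chi(f)\text{ is small}\}
\]
is a positive normalization.
\end{lem}

\begin{proof}
For each $f\in\cN$ there is a unique $c\in\L_0$ such that $\chi(f-c)$ is small. Since $\L_0\subset\cU$, this shows that $\cF=\cU\oplus\cN'$. The group $\L_0\oplus\cN$ is a ring, so $\cN'$ is closed under products. Finally, $\chi(z_n)=b$ is small for $n>0$.
\end{proof}

We write $e'_w$ and $S'_w$ for the vectors and classes defined by $\cN'$. All the results of Section \ref{sec:prop} apply to them.

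\subsection{Homology and $K$-homology}

\begin{theorem}[Specialization Property]\label{thm:spec}
For the formal group law $u+v-auv$, the classes $S_w$ and $S'_w$ are both equal to $[Z_w]$. In particular, they become $[X_w]$ in homology and $[\mathcal O_{X_w}]$ in $K$-homology.
\end{theorem}

\begin{proof}
This law is the case $b=0$. Let $\chi_0$ be $\chi$ followed by $b\mapsto0$. It kills $\cN$ and $\cN'$, so $\chi_0(e_{v,w})=\chi_0(e'_{v,w})=\delta_{v,w}$.

The connected smooth projective variety $Z_w$ has exactly one fixed point at which all weights are negative, namely the point over $w$. Hence $\chi_0(r_{v,w})=\delta_{v,w}$ as well. It follows that $\chi_0(c_{u,w})=0$ in Theorem \ref{thm:main} (2), and \eqref{eq:rigid} gives the first assertion. The second follows because $Z_w\to X_w$ is birational and Schubert varieties have rational singularities (\cite[Chapter VIII]{Kum}).
\end{proof}

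\subsection{Kazhdan--Lusztig classes}
Let $P=B$. Consider the Hecke algebra of $W$ over $\Z[a^{\pm1},b^{\pm1}]$, with the standard basis $T_v$ and the relation $(T_s-a)(T_s+b)=0$. Its bar involution exchanges $a$ and $b$ and fixes each $T_s+b$. In this normalization, the Kazhdan--Lusztig basis \cite{KL} consists of the bar-invariant elements
\[
\underline H_w=\sum_{v\le w}b^{\ell(w)-\ell(v)}P_{v,w}(a/b)\,T_v .
\]
The degree bound on $P_{v,w}$ says that the coefficient of $T_v$ is small for $v<w$.

For the reduced word $s_1\cdots s_l$ chosen for $u$, put $D_u=(T_{s_1}+b)\cdots(T_{s_l}+b)$, and write $\underline H_w=\sum_um_{u,w}D_u$. Up to the normalization of the parameters, the class $\sum_um_{u,w}[Z_u]$ is the {\it Kazhdan--Lusztig Schubert class} of Lenart--Zainoulline \cite{LZ}.

\begin{theorem}\label{thm:KL}
We have
\[
\chi(e'_{v,w})=b^{\ell(w)-\ell(v)}P_{v,w}(a/b).
\]
For the hyperbolic formal group law, $S'_w$ becomes $\sum_um_{u,w}[Z_u]$.
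\end{theorem}

\begin{proof}
For $g\in\cS$ put $\operatorname{ch}(g)=\sum_v\chi(g_v)T_v$. For $v<vs$ we have
\[
T_v(T_s+b)=T_{vs}+bT_v,\qquad T_{vs}(T_s+b)=a(T_{vs}+bT_v).
\]
Comparing with \eqref{eq:As} gives $\operatorname{ch}(A_sg)=\operatorname{ch}(g)(T_s+b)$, and hence $\operatorname{ch}(r_u)=D_u$.

Write $e'_w=\sum c_ur_u$. Then $\operatorname{ch}(e'_w)=\sum\chi(c_u)D_u$ is bar-invariant, because $\chi(c_u)\in H$ by \eqref{eq:rigid}. Thus $\operatorname{ch}(e'_w)-\underline H_w$ is bar-invariant, and all its coefficients are small. A coefficient at a maximal element of its support would be both symmetric and small, so the difference is zero. This proves the first formula and shows that $\chi(c_u)=m_{u,w}$.
\end{proof}

In Example \ref{ex:node} we have $\chi(e_{1,w})=b^3+ab^2$. So $S_w=S'_w$ there, and we recover the Kazhdan--Lusztig polynomial $1+q$.

\section{Torus equivariant Schubert classes}\label{sec:T}

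\subsection{Generic circles}
Let $G$ be of finite or affine type, with simple roots $\alpha_1,\dots,\alpha_r$. Fix a homomorphism $\gamma$ from the root lattice to $\Z$ which is positive on the simple roots, is injective on the real roots, and satisfies $\gamma(\alpha_1)=1$.

In finite type one can take $\gamma(\alpha_i)=7^{i-1}$, since no root has a coefficient larger than $6$. In affine type, number the roots so that $\alpha_r$ has coefficient $1$ in the null root. Modulo the null root, the differences of real roots form a finite set. Choose $\gamma(\alpha_1),\dots,\gamma(\alpha_{r-1})$ so that $\gamma$ kills no nonzero element of this set, represented in the span of $\alpha_1,\dots,\alpha_{r-1}$. Then take $\gamma(\alpha_r)$ large.

We have $T=S^1\times T'$, where $S^1$ is now the circle $\gamma$ and $T'=\ker\alpha_1$. For a character $\lambda$ put $x(\lambda)=c_1(\lambda-\gamma(\lambda)\alpha_1)$, and put $x_i=x(\alpha_i)$. Then
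\[
MU^*_{T'}(\mathrm{pt})=\L[[\mathbf x]],\qquad MU_T^*(\mathrm{pt})=\L[[t,\mathbf x]],\qquad \mathbf x=(x_2,\dots,x_r).
\]

For a $T$-manifold, we define the data of a component of the $S^1$-fixed set by \eqref{eq:data}, using $T'$-equivariant Chern roots and integrals. These data lie in $\cF[[\mathbf x]]$. For a real root $\beta$ we now put
\[
z_\beta=y_{\gamma(\beta)}(x(\beta)),
\]
which is the class of a point with weight $\beta$, and we define $d_v$ accordingly. Let $\cS_T$ consist of the vectors $g$ such that $(d_vg_v)_v$ is a $\cU[[\mathbf x]]$-linear combination of the data of $T$-equivariant maps $M\to X$. We extend $\rho_m$ and $\chi$ coefficientwise in $\mathbf x$, and define the class of $g$ by \eqref{eq:class}.

Let $\theta$ be the continuous $\L[[\mathbf x]]$-algebra automorphism of $\cF[[\mathbf x]]$ given by
\[
\theta\bigl(y_{\gamma(\beta)}(u)\bigr)=y_{\gamma(\beta)}\bigl(x(\beta)\pl u\bigr)
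\]
for the positive real roots $\beta$, and by the identity on the other generators. It is well defined because $\gamma$ is injective on the real roots.

\subsection{Basis Theorem in the torus equivariant case}

\begin{theorem}\label{thm:T}
Let $\cP$ be $\cN$ or $\cN'$, and put $\cP_T=\theta(\cP[[\mathbf x]])$. For each $w\in W^P$ there is a unique vector $e^T_w\in\cS_T$ with $e^T_{w,w}=1$ and $e^T_{v,w}\in\cP_T$ for $v\ne w$. The classes of these vectors form a basis of $MU_*^T(X)$ over $MU_T^*(\mathrm{pt})$.

Theorems \ref{thm:smooth}, \ref{thm:funct} (1), \ref{thm:rec} and \ref{thm:spec} hold for these classes $T$-equivariantly, with $\cU[[\mathbf x]]$ and $\cP_T$ in place of $\cU$ and $\cP$. For $\cP=\cN'$, so does Theorem \ref{thm:KL}.
\end{theorem}

\begin{proof}
The proofs of the theorems listed, and that of Theorem \ref{thm:main}, use the theory of circle actions only through the following three facts. We verify them in the present setting.

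(a) {\it We have $\cF[[\mathbf x]]=\cU[[\mathbf x]]\oplus\cP_T$. The group $\cP_T$ is closed under products and contains $z_\beta$ for all positive real roots $\beta$.}

The map $\cU[[\mathbf x]]\oplus\cP[[\mathbf x]]\to\cF[[\mathbf x]]$ given by $(c,p)\mapsto c+\theta(p)$ is continuous and $\Z[[\mathbf x]]$-linear. It is bijective modulo $(\mathbf x)$, since $\theta$ is the identity modulo $(\mathbf x)$. Hence it is bijective. The other two assertions hold because $\theta$ is a ring automorphism and $z_\beta=\theta(z_{\gamma(\beta)})$.

(b) {\it Lemmas \ref{lem:Bvar} and \ref{lem:key} hold for $\cS_T$ and $\cU[[\mathbf x]]$.}

The embedding of $\operatorname{Lie}U_v$ in the proof of Lemma \ref{lem:Bvar} is $T$-equivariant, so that lemma carries over. The proof of Lemma \ref{lem:loc} applies to $T$-manifolds and to classes $\xi\in MU^*_{T/\Z_m}(Y^{\Z_m})$, if we localize with respect to the circle and expand in powers of $\mathbf x$. It shows that no coefficient of a monomial in $\mathbf x$ has a pole in $t$. This property is preserved by taking $\cU[[\mathbf x]]$-linear combinations.

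In the proof of Lemma \ref{lem:key} we use the $T/\Z_m$-equivariant Thom class. Then $\xi|_v\,\rho_m(d_v)$ is a power series in $t$ and $\mathbf x$ with nonzero constant term. Hence no coefficient of $\rho_m(g_v)$ has a pole. Proposition \ref{prop:alg}, applied to each coefficient, gives $g_v\in\cU[[\mathbf x]]$.

(c) {\it Formula \eqref{eq:rigid} holds on $\cU[[\mathbf x]]$, and $\chi(z_\beta)$ is $b$ for $\beta>0$ and $a$ for $\beta<0$. The elements of $\chi(\cP_T)$ vanish at $b=0$, and for $\cP=\cN'$ their coefficients are small.}

Formula \eqref{eq:rigid} holds coefficientwise. Since $\chi$ sends each series $y_n(u)$ to a constant, we obtain the values of $\chi(z_\beta)$ and the identity $\chi\circ\theta=\chi$. The remaining assertions follow from this identity and the definitions of $\cN$ and $\cN'$.
\end{proof}

In particular, for $\cP=\cN'$ the hyperbolic specialization is the $T$-equivariant basis of \cite{LZ}, whatever the choice of $\gamma$.

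\subsection{Concluding remarks}
\begin{enumerate}
\item The normalization $\cN$ is fixed once and for all, independently of $G$, and the classes $S_w$ involve no further choice. We do not claim that $\cN$ is the only reasonable normalization; $\cN'$ is another one. The classes of Theorem \ref{thm:T} are defined in terms of $\gamma$, and we do not know a comparable construction for the full torus which avoids this choice.

\item One might also ask that the class of a singular variety be that of any small resolution. Totaro \cite{Tot} showed that this is impossible in complex bordism, since different small resolutions can have different classes. For positive normalizations the obstruction already appears for three-dimensional nodes. The cone $x_1x_{m+1}=x_2x_m$ has a small resolution with the data $z_1^2z_m+z_{-1}z_2z_{m+1}$. This is congruent to $z_2\omega_m$ modulo any positive normalization. Both $\rho_1(\omega_4-\omega_2)$ and $\rho_2(\omega_4-\omega_2)$ vanish at $t=0$. By Proposition \ref{prop:alg}, $z_2(\omega_4-\omega_2)$ is therefore a nonzero element of $\cU$. Hence no positive normalization contains the data of these resolutions for both $m=2$ and $m=4$.

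\item It would be interesting to find closed formulas for the expansion of the classes $S^\lambda$ of \S\ref{subsec:loop} in terms of the universal Schur $P$- and $Q$-functions of \cite{NN}.
\end{enumerate}

\end{document}
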